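\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\title{On the optimal volume growth of steady Ricci solitons with nonnegative curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we determine how slowly the volume of a positively curved steady gradient Ricci soliton can grow when collapsing is allowed. We prove that a complete $n$-dimensional steady soliton with nonnegative curvature operator and positive Ricci curvature has volume growth of order at least $r^{\lceil n/2\rceil}$. The exponent is optimal in every dimension, and the constant, which is explicit, is optimal in dimensions two and three. The proof rests on a monotonicity formula for the Lipschitz--Killing curvatures. For a closed even-dimensional Ricci flow with nonnegative curvature operator on $[0,T)$, the same formula gives the sharp inequality $\Vol(M,g(0))\geq\chi(M)(4\pi T)^{n/2}$, and we characterize the case of equality.
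\end{abstract}

\section{Introduction to the Main Results}

Steady solitons entered the theory of the Ricci flow through Hamilton's analysis of singularities \cite{Ha2}. They model slowly forming singularities, and they also describe the long-time behavior of nonnegatively curved flows on open manifolds \cite{CW}. In the first role they are noncollapsed, by Perelman's theorem \cite{P}. In general they need not be: Hamilton's cigar, Cao's K\"ahler solitons \cite{Cao}, and Lai's three-dimensional flying wings \cite{Lai} are all positively curved and collapsed. We use the following normalization.

\begin{Definition}[Steady soliton]
A complete Riemannian manifold $(M^n,g)$, together with a smooth function $f$, is a \emph{steady gradient Ricci soliton} if $\Ric=\nabla^2f$. The quantity $R+|\nabla f|^2$, where $R$ is the scalar curvature, is then constant. The soliton is \emph{normalized} if this constant is $1$.
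\end{Definition}

Throughout, manifolds are connected and of dimension $n\geq2$, and we write
\[
m:=\lfloor n/2\rfloor,\qquad\text{so that}\qquad n-m=\lceil n/2\rceil .
\]

Munteanu and Sesum \cite{MS} proved that every noncompact steady soliton has at least linear volume growth. Much more is true under a noncollapsing assumption. Chan, Ma and Zhang \cite{CMZ} derived the rate $r^{n/2}$ from a Sobolev inequality, and Bamler, Chan, Ma and Zhang \cite{BCMZ} obtained the optimal rate $r^{(n+1)/2}$ for solitons with bounded curvature and bounded Nash entropy. For possibly collapsed solitons with nonnegative sectional curvature, the rigidity theorem of Catino, Mastrolia and Monticelli \cite{CMM}, which extends one of Deruelle \cite{D}, implies that the growth is at least quadratic unless the soliton is flat or is a quotient of the product of the cigar and $\mathbb{R}^{n-2}$.

The last bound does not improve with the dimension. In K\"ahler geometry, on the other hand, Chen and Zhu \cite{CZ} proved that positive bisectional curvature forces the volume to grow at least like $r^{n/2}$, where $n$ is the real dimension, and no noncollapsing is needed. Their argument uses the complex structure. These results leave the Riemannian question open:
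\begin{quotation}
\noindent\textbf{Problem.} \emph{What is the smallest volume growth rate of an $n$-dimensional steady soliton with nonnegative curvature operator and positive Ricci curvature? Is it at least $r^{n/2}$?}
\end{quotation}
Some positivity has to be assumed, because the product of the cigar with a flat torus has linear growth. The soliton equation is needed too, because $\mathbb{R}^n$ carries asymptotically cylindrical metrics with positive curvature operator. Our first theorem solves the problem in all dimensions.

\begin{Theorem}\label{MainTheorem1}
Let $(M^n,g,f)$ be a complete normalized steady gradient Ricci soliton with nonnegative curvature operator and positive Ricci curvature. Then, for every $p\in M$,
\begin{equation}\label{gamma}
\liminf_{r\to\infty}\frac{\Vol\big(B(p,r)\big)}{r^{\lceil n/2\rceil}}\ \geq\ \gamma_n:=
\begin{cases}
(4\pi)^m&\text{if } n=2m,\\[4pt]
\dfrac{2(4\pi)^m}{m+1}&\text{if } n=2m+1.
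\end{cases}
\end{equation}
\end{Theorem}

The exponent is attained by the product of $m$ cigars if $n=2m$, and by the Bryant soliton if $n=2m+1$. In odd dimensions, therefore, the rate of \cite{BCMZ} holds for these solitons without any entropy bound. The constant is attained by the cigar if $n=2$ and by the Bryant soliton if $n=3$, for which $\Vol(B(p,r))$ is asymptotic to $4\pi r$ and to $4\pi r^2$, respectively. We do not claim that $\gamma_n$ is optimal for $n\geq4$. Note also that $f$ is not assumed to have a critical point.

The mechanism is easiest to see on a closed manifold. Let $L_k$ be the Lipschitz--Killing curvature of degree $k$ in the curvature tensor, normalized as in section 2. Thus $L_0=1$, $L_1=R/2$, and, if $n=2m$, then $(2\pi)^{-m}L_m$ is the Gauss--Bonnet--Chern integrand.

\begin{Theorem}\label{MainTheorem2}
Let $(M^n,g(t))_{t\in[0,T)}$, where $T<\infty$, be a closed Ricci flow with nonnegative curvature operator. Then
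\begin{equation}\label{functional}
\mathcal{V}(t):=\sum_{k=0}^m(2t)^k\int_ML_k\,dg_t
\end{equation}
is nonincreasing. If $n$ is even, then
\begin{equation}\label{lifespan}
\Vol\big(M,g(0)\big)\geq\chi(M)\,(4\pi T)^{n/2}.
\end{equation}
Equality holds in \eqref{lifespan} if and only if the universal cover of $(M,g(0))$ is a Riemannian product of $n/2$ nonnegatively curved two-spheres, each of area $8\pi T$.
\end{Theorem}

For surfaces, \eqref{lifespan} comes from the familiar fact that area is lost at the rate $4\pi\chi(M)$. Cabezas-Rivas and Wilking \cite{CW} found an exact relation of this kind for open nonnegatively curved three-manifolds, as well as a lower bound for the lifespan in terms of volume in all dimensions. Inequality \eqref{lifespan} bounds the lifespan from above.

The main observation behind both theorems is that
\[
\frac{d}{dt}\int L_k\,dg_t\leq-2(k+1)\int L_{k+1}\,dg_t,
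\]
the deficit being a Weitzenb\"ock curvature term. This chain of inequalities starts at the volume and ends, after $m$ steps, at a quantity which the Euler characteristic keeps away from zero. Each step gains one power of time. On a steady soliton a ball of radius $r$ survives for a time of order $r$, so each step gains one power of $r$. In odd dimensions there is one more power, because the Gauss--Bonnet--Chern theorem applies to each level set of a convex exhaustion.

The individual ingredients have a long history. The first variation of $\int L_k$ is given by Lovelock's tensors \cite{Lov}; see Labbi \cite{Lab}. The sign of the Weitzenb\"ock term is due to Gallot and Meyer \cite{GM}. The monotonicity of $\int L_1$ is used, for example, by Lott \cite{Lot}. Applying the Gauss--Bonnet--Chern theorem to convex hypersurfaces in order to bound volume from below is an idea of Greene and Wu \cite{GW2}. Recently Ge, Li and Li \cite{GLL} and Xu \cite{X} have used the signs of the terms in Chern's formula to bound the total scalar curvature from above.

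Our first application removes the assumption of positive Ricci curvature. The case $\rho=2$ of the splitting below is the cigar case of \cite{D,CMM}.

\begin{Corollary}\label{rank}
Let $(M^n,g,f)$ be a complete nonflat steady gradient Ricci soliton with nonnegative curvature operator, and let $\rho$ be the rank of its Ricci tensor. Then
\[
\liminf_{r\to\infty}r^{-\lceil\rho/2\rceil}\Vol\big(B(p,r)\big)>0.
\]
In particular, if $\liminf_{r\to\infty}r^{-j-1}\Vol(B(p,r))=0$ for an integer $1\leq j<n/2$, then $\rho\leq2j$ and the universal cover splits off $\mathbb{R}^{n-2j}$.
\end{Corollary}

Self-similarity affects only the value of the constant. The exponent is the same for all immortal flows of bounded curvature.

\begin{Corollary}\label{immortal}
Let $(M^n,g(t))_{t\in[0,\infty)}$ be a complete noncompact Ricci flow with nonnegative curvature operator and $R\leq1$. Then
\[
\liminf_{r\to\infty}r^{-\lceil n/2\rceil}\Vol_{g(0)}\big(B_{g(0)}(p,r)\big)\geq c(n)\chi(M),
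\]
where $c(n)>0$ depends only on $n$.
\end{Corollary}

Finally, the monotonicity formula limits the rate at which a closed ancient solution can collapse backward in time.

\begin{Corollary}\label{ancient}
Let $(M^n,g(t))_{t\in(-\infty,0)}$ be a closed ancient Ricci flow with nonnegative curvature operator. If $n$ is even, then $\Vol(M,g(t))\geq\chi(M)(4\pi|t|)^{n/2}$ for all $t<0$. If $n$ is odd and the curvature operator is positive, then
\[
\liminf_{t\to-\infty}|t|^{-(n-1)/2}\Vol\big(M,g(t)\big)>0.
\]
\end{Corollary}

The odd-dimensional rate is attained by the ancient solutions of Bakas, Kong and Ni \cite{BKN} which collapse along the Hopf circles. We remark that our proofs use the sign of the full curvature operator. They do not decide whether Theorem \ref{MainTheorem1} holds under nonnegative sectional curvature alone when $n\geq4$.

Section 2 contains the algebra of the Lipschitz--Killing curvatures. In section 3 we compute their evolution and localize the monotonicity formula. In section 4 we bound $\int L_m$ from below and prove the two theorems. The corollaries are derived in section 5.

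\section{The Lipschitz--Killing Curvatures}

We use the calculus of double forms; see \cite{K,Lab}. A double form of type $(p,q)$ is a section of $\Lambda^pT^*M\otimes\Lambda^qT^*M$, and the product is
\[
(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta').
\]
Symmetric two-tensors are double forms of type $(1,1)$. The forms of the types $(p,p)$, which we call \emph{diagonal}, commute with one another. For these we set $\tr(\alpha\otimes\beta)=\langle\alpha,\beta\rangle$. Here, given an orthonormal frame $e_i$ with dual frame $e^i$, the forms $e^{i_1}\wedge\dots\wedge e^{i_p}$ with $i_1<\dots<i_p$ are orthonormal.

We write $A\geq0$ if at each point $A$ is a sum of terms $\xi\otimes\xi$. Products of nonnegative double forms are nonnegative, and $|A|\leq\tr A$ if $A\geq0$.

Our convention for the curvature is $(\nabla_i\nabla_j-\nabla_j\nabla_i)X_k=R_{ijkl}X_l$, so that $R_{1212}$ is a sectional curvature. Repeated frame indices are summed. Put
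\[
\Rm=\tfrac14R_{ijkl}\,(e^i\wedge e^j)\otimes(e^k\wedge e^l).
\]
The curvature operator is nonnegative exactly when $\Rm\geq0$. In that case, at each point,
\begin{equation}\label{squares}
\Rm=\sum_a\omega^a\otimes\omega^a,\qquad \omega^a=\tfrac12\omega^a_{ij}\,e^i\wedge e^j,\qquad R_{ijkl}=\sum_a\omega^a_{ij}\omega^a_{kl},
\end{equation}
with skew-symmetric matrices $(\omega^a_{ij})$. For $k\geq0$ define
\[
L_k:=\frac1{k!}\tr(\Rm^k),\qquad Q_k:=\frac1{k!}\Rm^k\,\Ric,
\]
and let $Q_{-1}=0$. Then $L_k=0$ for $k>m$. If $\Rm\geq0$, then $L_k\geq0$ and $Q_k\geq0$.

The following inequality is the computation of Gallot and Meyer \cite{GM}, written in the form that we need.

\begin{Lemma}\label{algebra}
If $\Rm\geq0$, then for every $k\geq0$,
\begin{equation}\label{key}
\tr Q_k\geq2(k+1)L_{k+1}.
\end{equation}
If equality holds at a point for $k=1$, then any two elements of the image of the curvature operator at that point commute in $\mathfrak{so}(n)$.
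\end{Lemma}

\begin{proof}
Let $\varepsilon_i$ denote exterior multiplication by $e^i$ and let $\iota_i$ be its adjoint, so that $\varepsilon_k\iota_i+\iota_i\varepsilon_k=\delta_{ik}$. For any exterior form $\xi$, \eqref{squares} gives
\[
\sum_a\big|\omega^a_{ij}\iota_i\varepsilon_j\xi\big|^2
=R_{ijkl}\langle\varepsilon_k\iota_i\varepsilon_j\xi,\varepsilon_l\xi\rangle
=\Ric_{jl}\langle\varepsilon_j\xi,\varepsilon_l\xi\rangle-R_{ijkl}\langle\varepsilon_k\varepsilon_j\xi,\varepsilon_i\varepsilon_l\xi\rangle.
\]
The last inner product is skew in $j$ and $k$. By the first Bianchi identity, we may therefore replace its coefficient with $\frac12(R_{ijkl}-R_{ikjl})=\frac12R_{ilkj}$. The last sum then becomes $2\sum_a|\omega^a\wedge\xi|^2$, and we obtain
\begin{equation}\label{weitzenbock}
\tr\big(\Ric\,(\xi\otimes\xi)\big)-2\tr\big(\Rm\,(\xi\otimes\xi)\big)=\sum_a\big|\omega^a_{ij}\iota_i\varepsilon_j\xi\big|^2\geq0.
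\end{equation}
Since $\Rm^k/k!$ is a sum of terms $\xi\otimes\xi$, this proves \eqref{key}. For $k=1$ the forms $\xi$ are the $\omega^b$, and $\omega^a_{ij}\iota_i\varepsilon_j\omega^b$ is the two-form with matrix $[\omega^a,\omega^b]$. This proves the last assertion.
\end{proof}

We shall also use the operators
\[
DA=(e^i\otimes1)\nabla_iA,\qquad \widetilde DA=(1\otimes e^i)\nabla_iA.
\]
The second Bianchi identity says that $D\Rm=\widetilde D\Rm=0$. For diagonal $A$ and $B$ we have $D(AB)=(DA)B+(DB)A$. If $B$ has type $(p-1,p)$, then $\tr DB$ is the divergence of the vector field with components $\tr((e^i\otimes1)B)$, and similarly for $\widetilde D$. Hence, for a smooth compactly supported function $\psi$ and a diagonal form $A$,
\begin{equation}\label{parts}
\int\psi\tr DB=-\int\tr\big((d\psi\otimes1)B\big),\qquad
\int\psi\tr(D\widetilde DA)=\int\tr\big(\nabla^2\psi\cdot A\big).
\end{equation}

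In this notation the Gauss--Bonnet--Chern theorem reads as follows. Orientability is not required.

\begin{Proposition}[Chern \cite{Ch}]\label{GBC}
Let $\Omega$ be a compact Riemannian manifold of dimension $2m$, whose boundary, possibly empty, has second fundamental form $\mathrm{II}$. There are universal constants $c_{m,k}$ such that
\[
(2\pi)^m\chi(\Omega)=\int_\Omega L_m+\sum_{k=0}^{m-1}c_{m,k}\int_{\partial\Omega}\tr\big((\Rm|_{\partial\Omega})^k\,\mathrm{II}^{\,2m-1-2k}\big).
\]
Here $\Rm|_{\partial\Omega}$ is the restriction of the curvature of $\Omega$ to vectors tangent to $\partial\Omega$.
\end{Proposition}

\section{The Monotonicity Formula}

We begin with the pointwise version of the classical first variation of $\int L_k$ (cf. \cite{Lov,Lab}). The precise divergence term matters for the localization, so we include the proof.

\begin{Lemma}\label{evolution}
Along any Ricci flow,
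\begin{equation}\label{evol}
\partial_t\big(L_k\,dg_t\big)=\big(-\tr Q_k+\tr(D\widetilde DQ_{k-1})\big)\,dg_t.
\end{equation}
\end{Lemma}

\begin{proof}
Let $h=\partial_tg$. The standard variation formula for the curvature is
\[
\partial_tR_{ijkl}=\tfrac12\big(R_{ijpl}h_{pk}+R_{ijkp}h_{pl}\big)
-\tfrac12\big(\nabla_i\nabla_kh_{jl}-\nabla_j\nabla_kh_{il}-\nabla_i\nabla_lh_{jk}+\nabla_j\nabla_lh_{ik}\big).
\]
That is, $\partial_t\Rm=\frac12\hat h(\Rm)-\frac12D\widetilde Dh$, where $\hat h$ is the derivation $h_{ij}\varepsilon_i\iota_j$ acting on the second factor. For a diagonal form $A$ we have
\[
\partial_t\tr A=\tr(\partial_tA)-\tr\hat h(A),\qquad \tr(hA)=\tr h\,\tr A-\tr\hat h(A).
\]
Using these identities, $\partial_t\,dg_t=\frac12\tr h\,dg_t$, and the second Bianchi identity, we find
\begin{align*}
\partial_t\big(\tr(\Rm^k)\,dg_t\big)
&=\Big(\tfrac12\tr h\,\tr(\Rm^k)-\tfrac12\tr\hat h(\Rm^k)-\tfrac k2\tr\big(\Rm^{k-1}D\widetilde Dh\big)\Big)dg_t\\
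&=\Big(\tfrac12\tr(\Rm^kh)-\tfrac k2\tr\big(D\widetilde D(\Rm^{k-1}h)\big)\Big)dg_t.
\end{align*}
Now set $h=-2\Ric$ and divide by $k!$.
\end{proof}

On an open manifold we cut off with convex functions. We need two standard facts about them.

\begin{Proposition}[Greene--Wu \cite{GW1}, Greene--Shiohama \cite{GS}]\label{convex}
Let $U\geq0$ be a proper, convex, $1$-Lipschitz function on a complete manifold $(M,g)$.
\begin{enumerate}[(1)]
\item For every compact set $K$ and every $\delta>0$ there is a smooth function $v$, defined near $K$, such that on $K$
\[
|v-U|\leq\delta,\qquad|\nabla v|\leq1+\delta,\qquad\nabla^2v\geq-\delta g.
\]
\item For every $s>\min U$, the inclusion $\{U\leq s\}\subset M$ is a homotopy equivalence.
\end{enumerate}
\end{Proposition}

\begin{Definition}\label{exhaustion}
Let $(M,g(t))_{t\in[0,\infty)}$ be a complete noncompact Ricci flow, let $p\in M$, and let $A>0$. A \emph{convex exhaustion of speed $A$} is a continuous function $(x,t)\mapsto u_t(x)\geq0$ such that
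\begin{enumerate}[(a)]
\item each $u_t$ is convex and $1$-Lipschitz with respect to $g(t)$, and vanishes somewhere;
\item $u_t(x)+At$ is nondecreasing in $t$ for each $x$;
\item $u_0(x)/d_{g(0)}(p,x)\to1$ as $x\to\infty$.
\end{enumerate}
\end{Definition}

By (b) and (c), each $u_t$ is proper. A function $u_0$ with the required properties exists whenever the sectional curvature is nonnegative. Indeed, let
\begin{equation}\label{busemann}
b(x)=\lim_{i\to\infty}\big(i-d(x,F_i)\big),\qquad F_i=M\setminus B(p,i).
\end{equation}
This function is $1$-Lipschitz and vanishes at $p$. It is convex by Hessian comparison, and $b(\sigma(s))=s$ on every ray $\sigma$ from $p$. Suppose $d_j=d(p,x_j)\to\infty$. After passing to a subsequence, minimal geodesics from $p$ to $x_j$ make angles $\alpha_j\to0$ with a ray $\sigma$. Toponogov's theorem gives $d(x_j,\sigma(d_j))\leq\alpha_jd_j$, so $(1-\alpha_j)d_j\leq b(x_j)\leq d_j$. Thus $\max(b,0)$ satisfies (a) and (c).

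For the rest of the paper, fix $\epsilon\in(0,\frac14)$ and a smooth nonincreasing function $\eta:\mathbb{R}\to[0,1]$ with $\eta=1$ on $(-\infty,1-\epsilon]$ and $\eta=0$ on $[1,\infty)$. In sections 3 and 4, the letter $C$ denotes constants depending only on $n$, $\epsilon$, and $\eta$.

\begin{Proposition}\label{local}
Let $(M^n,g(t))_{t\in[0,\infty)}$ be a complete noncompact Ricci flow with $\Rm\geq0$ and with a convex exhaustion $u_t$ of speed $A$. For $r>0$ set
\[
\varphi_t=\eta\Big(\frac{u_t+At}{r}\Big),\qquad V_k(t)=\int_M\varphi_t^{2k+2}L_k\,dg_t,\qquad \lambda=2(1-\epsilon).
\]
If $r$ is sufficiently large, then
\begin{gather}
(\lambda t)^kV_k(t)\leq V_0(0)\qquad\text{for }0\leq k<m\text{ and }0\leq t\leq r/A,\label{lowerorder}\\
\lambda^m\int_0^{r/A}mt^{m-1}V_m(t)\,dt\leq V_0(0).\label{toporder}
\end{gather}
\end{Proposition}

\begin{proof}
Put $E_k(t)=\int\varphi_t^{2k+2}\tr Q_k\,dg_t$ for $k\geq0$, and $E_{-1}=0$. The functions $\varphi_t$ are nonincreasing in $t$ and supported in the compact set $\{u_0\leq r\}$. Since $L_k\geq0$, Lemma \ref{evolution} bounds the upper right derivative of the continuous function $V_k$:
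\[
\frac{d^+}{dt}V_k\leq-E_k+\int\varphi_t^{2k+2}\tr(D\widetilde DQ_{k-1})\,dg_t.
\]

To estimate the last term, fix $t$. Let $v$ approximate $U=u_t+At$ on $\{U\leq2r\}$ as in Proposition \ref{convex}(1), with $\delta<\min(1,r,1/r)$, and let $\psi=\eta(v/r)$, extended by zero. Because $\eta'\leq0$, the lower bound for $\nabla^2v$ gives
\[
\nabla^2\big(\psi^{2k+2}\big)\leq Cr^{-2}\psi^{2k}g.
\]
Since $Q_{k-1}\geq0$, it follows from \eqref{parts} that
\[
\int\psi^{2k+2}\tr(D\widetilde DQ_{k-1})\,dg_t\leq Cr^{-2}\int\psi^{2k}\tr Q_{k-1}\,dg_t.
\]
Letting $\delta\to0$, we conclude that
\begin{equation}\label{chain}
\frac{d^+}{dt}V_k\leq-E_k+Cr^{-2}E_{k-1}.
\end{equation}

The error at each step is thus a small multiple of the good term at the preceding step. Take $r$ so large that $C\lambda tr^{-2}\leq\epsilon$ for $t\leq r/A$. By Lemma \ref{algebra} and $\varphi_t\leq1$, we have $E_k\geq2(k+1)V_{k+1}$. Therefore $F(t)=\sum_{k=0}^{m-1}(\lambda t)^kV_k(t)$ satisfies
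\[
\frac{d^+}{dt}F\leq\sum_{k=1}^{m-1}\lambda k(\lambda t)^{k-1}V_k-(1-\epsilon)\sum_{k=0}^{m-1}(\lambda t)^kE_k
\leq-\lambda^m mt^{m-1}V_m.
\]
Both assertions follow by integration, since $F(0)=V_0(0)$ and all the $V_k$ are nonnegative.
\end{proof}

\section{The Euler Characteristic and Volume Growth}

It remains to bound $V_m$ from below, and this is a statement about a single metric. The Gauss--Bonnet--Chern theorem will produce terms containing the Hessian of the exhaustion, for which we have no pointwise upper bound. We control them with a divergence identity modeled on the transgression forms of Chern \cite{Ch} and of Mathai and Quillen \cite{MQ}.

For a smooth function $v$, write
\[
H=\nabla^2v,\qquad\theta=1\otimes dv,\qquad w=\tfrac12|\nabla v|^2,\qquad S_{k,j}=\frac{\Rm^kH^j}{k!\,j!},
\]
with $S_{k,j}=0$ if an index is negative. Let $\iota$ denote contraction of the second factor with $\nabla v$.

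\begin{Lemma}\label{transgression}
Let $d\geq1$, and let $G_{-1},G_0,G_1,\dots$ be smooth functions of one variable such that $G_k'=-G_{k-1}$ for $0\leq2k\leq d-1$. Put $Z=\sum_{2k+j=d-1}G_k(w)S_{k,j}$. Then
\begin{equation}\label{divergence}
\tr D(\theta Z)=\sum_{2k+j=d}\Big(jG_k(w)\tr S_{k,j}-G_{k-1}(w)\tr\big(\theta\,\iota S_{k,j}\big)\Big),
\end{equation}
where the first summand is understood to be zero when $j=0$.
\end{Lemma}

\begin{proof}
We have $D\theta=H$ and $\iota H=dw\otimes1=Dw$. The Ricci identity gives
\[
DH=\tfrac12R_{ijkl}\nabla_lv\,(e^i\wedge e^j)\otimes e^k=-\iota\Rm.
\]
On diagonal forms $\iota$ obeys the same product rule as $D$, namely $\iota(AB)=(\iota A)B+(\iota B)A$. Consequently
\[
DS_{k,j}=-(\iota\Rm)S_{k,j-1},\qquad \iota S_{k,j}=(\iota\Rm)S_{k-1,j}+(Dw)S_{k,j-1}.
\]
It follows that
\[
DZ=-\sum_{2k+j=d-1}\Big(G_{k-1}\,(Dw)S_{k,j}+G_k\,(\iota\Rm)S_{k,j-1}\Big)=-\sum_{2k+j=d}G_{k-1}\,\iota S_{k,j}.
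\]
To finish, use $D(\theta Z)=HZ+\theta\,DZ$ and $HS_{k,j-1}=jS_{k,j}$.
\end{proof}

\begin{Lemma}\label{mixed}
Suppose that $\Rm\geq0$, $|\nabla v|\leq2$, and $\nabla^2v\geq-g$ on an open set in which $\varphi=\eta(v)$ has compact support. Then
\begin{equation}\label{almostpositive}
|S_{k,j}|\leq\tr S_{k,j}+C\sum_{i<j}|S_{k,i}|,
\end{equation}
and, for $2k+j\leq n$,
\begin{equation}\label{mixedbound}
I_{k,j}:=\int\varphi^{2k+j+2}|S_{k,j}|\leq C\sum_{2l\leq2k+j}\int\varphi^{2l+2}L_l.
\end{equation}
\end{Lemma}

\begin{proof}
The double form $\Rm^k(H+g)^j/(k!\,j!)$ is nonnegative, so its norm is at most its trace. It differs from $S_{k,j}$ by $\sum_{i<j}S_{k,i}\,g^{j-i}/(j-i)!$. This proves \eqref{almostpositive}.

We prove \eqref{mixedbound} by induction on $j$. The case $j=0$ holds because $|S_{k,0}|\leq L_k$. Let $j_0\geq1$ and $d=2k_0+j_0\leq n$. Apply Lemma \ref{transgression} with $G_k=0$ for $k<k_0$ and
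\[
G_k(w)=\frac{(-w)^{k-k_0}}{(k-k_0)!}\qquad\text{for }k\geq k_0.
\]
Since $|\nabla v|\leq2$, we get
\[
j_0\tr S_{k_0,j_0}\leq\tr D(\theta Z)+C\sum_{\substack{2k+j=d\\ j<j_0}}|S_{k,j}|,\qquad
|Z|\leq C\sum_{\substack{2k+j=d-1\\ j<j_0}}|S_{k,j}|.
\]
Multiply the first inequality by $\varphi^{d+2}$ and integrate. By \eqref{parts}, the divergence term contributes at most $C\int\varphi^{d+1}|Z|$. Together with \eqref{almostpositive} and $\varphi\leq1$, this gives
\[
I_{k_0,j_0}\leq C\sum_{\substack{2k+j\leq d\\ j<j_0}}I_{k,j},
\]
which completes the induction.
\end{proof}

\begin{Proposition}\label{euler}
Let $(M^n,g)$ be complete and noncompact, with $\Rm\geq0$ and $\chi(M)>0$. Let $U\geq0$ be proper, convex, and $1$-Lipschitz, and let $r>0$ satisfy
\[
\mu:=\min U\leq(1-3\epsilon)r,\qquad\operatorname{diam}\{U\leq r\}\leq3r.
\]
Then the numbers $V_k=\int_M\eta(U/r)^{2k+2}L_k$ satisfy
\[
V_m+C\sum_{k<m}r^{2k-2m}V_k\ \geq\
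\begin{cases}
(2\pi)^m\chi(M)&\text{if }n=2m,\\[2pt]
2(2\pi)^m\chi(M)\big((1-3\epsilon)r-\mu\big)&\text{if }n=2m+1.
\end{cases}
\]
\end{Proposition}

\begin{proof}
By scaling we may assume that $r=1$. Let $v$ approximate $U$ on $\{U\leq2\}$ as in Proposition \ref{convex}(1), with $\delta\leq\epsilon/100$. All sets defined by $v$ are taken inside $\{U\leq2\}$. Put $V_k^\delta=\int\eta(v)^{2k+2}L_k$, so that $V_k^\delta\to V_k$ as $\delta\to0$. Every error term below will be bounded by
\[
\mathcal{E}:=\sum_{2k+j\leq2m-1}|S_{k,j}|,
\]
and Lemma \ref{mixed} gives
\begin{equation}\label{error}
\int_{\{v\leq1-\epsilon\}}\mathcal{E}\leq C\sum_{k<m}V_k^\delta.
\end{equation}

\emph{Step 1: the level sets.} Suppose $\mu+\epsilon/2\leq U(x)\leq1$. A minimal geodesic from $x$ to a minimum point of $U$ has length at most $3$, and it stays in $\{U\leq1\}$ by convexity. Taylor's formula along this geodesic gives $3|\nabla v|(x)\geq\epsilon/2-2\delta-9\delta/2$. Hence
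\begin{equation}\label{gradient}
|\nabla v|\geq\epsilon/10\qquad\text{on }\{\mu+\epsilon/2\leq U\leq1\}.
\end{equation}
Let $J=[\mu+\epsilon,1-\epsilon]$, an interval of length at least $\epsilon$. For $s\in J$, the set $\Omega_s=\{v\leq s\}$ is a compact domain with smooth boundary $\Sigma_s$ and second fundamental form $\mathrm{II}=|\nabla v|^{-1}H|_{\Sigma_s}$. Consider the inclusions
\[
\{U\leq s-\delta\}\subset\Omega_s\subset\{U\leq s+\delta\}\subset\Omega_{s+2\delta}.
\]
The composition of the first two is a homotopy equivalence by Proposition \ref{convex}(2). So is the composition of the last two, by \eqref{gradient}. The middle inclusion therefore induces an isomorphism on homology, and $\chi(\Omega_s)=\chi(M)$.

\emph{Step 2: even dimensions.} Let $n=2m$. Proposition \ref{GBC} and \eqref{gradient} give
\[
(2\pi)^m\chi(M)\leq V_m^\delta+C\int_{\Sigma_s}\mathcal{E}\qquad\text{for all }s\in J.
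\]
Average over $J$, apply the coarea formula and \eqref{error}, and let $\delta\to0$.

\emph{Step 3: odd dimensions.} Let $n=2m+1$, so that $\chi(\Sigma_s)=2\chi(\Omega_s)=2\chi(M)$. By the Gauss equation, the intrinsic curvature of $\Sigma=\Sigma_s$ is $\Rm|_\Sigma+\frac12\mathrm{II}^2$. Its top Lipschitz--Killing curvature is therefore
\begin{equation}\label{gauss}
L_m^\Sigma=\sum_{2k+j=2m}(j-1)!!\,|\nabla v|^{-j}\tr\big(S_{k,j}|_\Sigma\big),
\end{equation}
where $(-1)!!=1$. On $\{v\in J\}$, apply Lemma \ref{transgression} with $d=2m$ and
\[
G_k(w)=(2m-2k-3)!!\,(2w)^{k-m+\frac12},\qquad-1\leq k\leq m-1.
\]
These functions satisfy $G_k'=-G_{k-1}$. They are positive, and they are bounded by $C$ because of \eqref{gradient}. Splitting forms into their tangential and normal parts shows that, for every diagonal form $S$,
\[
\tr(\theta\,\iota S)=2w\big(\tr S-\tr(S|_\Sigma)\big).
\]
If $2k+j=2m$, then $2wG_{k-1}=(j-1)!!\,|\nabla v|^{1-j}$. If moreover $k<m$, then $jG_k-2wG_{k-1}=G_k$. Thus \eqref{divergence} and \eqref{gauss} yield
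\[
\tr D(\theta Z)=|\nabla v|L_m^\Sigma-|\nabla v|L_m+\sum_{k<m}G_k\tr S_{k,2m-2k}.
\]
By \eqref{almostpositive}, the last sum is at least $-C\mathcal{E}$. Hence
\begin{equation}\label{odd}
|\nabla v|L_m^\Sigma\leq(1+\delta)L_m+\tr D(\theta Z)+C\mathcal{E},\qquad|Z|\leq C\mathcal{E}.
\end{equation}

Choose a smooth function $\zeta:\mathbb{R}\to[0,1]$, supported in $J$, with $\int\zeta\geq1-3\epsilon-\mu$ and $|\zeta'|\leq C$. Multiply the first inequality in \eqref{odd} by $\zeta(v)$ and integrate. On the left use the coarea formula and Proposition \ref{GBC} for the closed manifolds $\Sigma_s$. On the right use \eqref{parts} and \eqref{error}. The result is
\[
2(2\pi)^m\chi(M)(1-3\epsilon-\mu)\leq(1+\delta)V_m^\delta+C\sum_{k<m}V_k^\delta.
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

We now combine this lower bound with the local monotonicity formula.

\begin{Proposition}\label{growth}
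Let $(M^n,g(t))_{t\in[0,\infty)}$ be a complete noncompact Ricci flow with $\Rm\geq0$ which has a convex exhaustion of speed $A$. Then, with $\gamma_n$ as in \eqref{gamma},
\[
\liminf_{r\to\infty}\frac{\Vol_{g(0)}\big(B_{g(0)}(p,r)\big)}{r^{n-m}}\geq\frac{\gamma_n\,\chi(M)}{A^m}.
\]
\end{Proposition}

\begin{proof}
The Euler characteristic is defined, by the soul theorem \cite{CG}, and we may assume that it is positive. Take $r$ so large that Proposition \ref{local} applies and
\[
\{u_0\leq r\}\subset B_{g(0)}\big(p,(1+\epsilon)r\big).
\]
Set $T=(1-3\epsilon)r/A$. For $t\in(0,T]$, the function $U=u_t+At$ has minimum $At\leq(1-3\epsilon)r$. Since $\{U\leq r\}\subset\{u_0\leq r\}$ and $g(t)\leq g(0)$, the $g(t)$-diameter of $\{U\leq r\}$ is at most $3r$. Proposition \ref{euler} and \eqref{lowerorder} now give
\[
V_m(t)\geq(2\pi)^m\chi(M)\,\ell(t)-CV_0(0)\sum_{k<m}r^{2k-2m}t^{-k},
\]
where $\ell(t)=1$ if $n$ is even and $\ell(t)=2A(T-t)$ if $n$ is odd. Inserting this into \eqref{toporder}, we obtain
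\begin{align*}
\Big(1+C\sum_{k<m}(T/r^2)^{m-k}\Big)V_0(0)
&\geq(1-\epsilon)^m(4\pi)^m\chi(M)\int_0^Tmt^{m-1}\ell(t)\,dt\\
&=(1-\epsilon)^m(1-3\epsilon)^{n-m}\,\frac{\gamma_n\chi(M)}{A^m}\,r^{n-m}.
\end{align*}
Here $T/r^2\to0$ as $r\to\infty$, and $V_0(0)\leq\Vol_{g(0)}(B_{g(0)}(p,(1+\epsilon)r))$. Let $r\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem1}]
Since $\nabla^2f=\Ric>0$, the function $f$ cannot attain a maximum on a closed totally geodesic submanifold of positive dimension. Hence $M$ is noncompact and its soul \cite{CG} is a point. In particular, $\chi(M)=1$.

Let $\Phi_t$ be the flow of $-\nabla f$, which is complete because $|\nabla f|\leq1$. Then $g(t)=\Phi_t^*g$ is a Ricci flow. With $b$ as in \eqref{busemann}, put $u_t=\max(b,0)\circ\Phi_t$. Properties (a) and (c) of Definition \ref{exhaustion} hold because $\Phi_t:(M,g(t))\to(M,g)$ is an isometry. Property (b) holds with $A=1$, because $b$ is $1$-Lipschitz and the trajectories of $\Phi_t$ have speed at most $1$. The theorem follows from Proposition \ref{growth}.
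\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem2}]
On a closed manifold the divergence term in \eqref{evol} integrates to zero. Since $L_{m+1}=0$, Lemmas \ref{evolution} and \ref{algebra} give
\begin{equation}\label{derivative}
\mathcal{V}'(t)=-\sum_{k=0}^m(2t)^k\int_M\big(\tr Q_k-2(k+1)L_{k+1}\big)\,dg_t\leq0.
\end{equation}
If $n=2m$, then by Proposition \ref{GBC},
\[
\Vol\big(M,g(0)\big)=\mathcal{V}(0)\geq\mathcal{V}(t)\geq(2t)^m\int_ML_m\,dg_t=(4\pi t)^m\chi(M).
\]
Letting $t\to T$ proves \eqref{lifespan}.

Suppose that equality holds. Then $\chi(M)>0$ and $\mathcal{V}$ is constant. By \eqref{derivative} and Lemma \ref{algebra}, the image of the curvature operator is abelian at every point, for all $t\in(0,T)$. By Hamilton's strong maximum principle \cite[Section 8]{Ha1}, this image is invariant under parallel transport for all small $t>0$. It is then the holonomy algebra of $g(t)$, by the Ambrose--Singer theorem. Irreducible orthogonal representations of a connected abelian group have dimension at most two. Hence the universal cover $(\widetilde M,g(t))$ is a product of nonflat surfaces and a Euclidean space.

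A nontrivial Euclidean factor would force $L_m\equiv0$, which contradicts $\chi(M)>0$. The universal cover of a closed nonnegatively curved manifold is compact if it has no Euclidean factor \cite{CG}. Therefore $(\widetilde M,g(t))$ is a product of $m$ two-spheres. A product decomposition persists forward in time, by uniqueness of the Ricci flow, and the de Rham decomposition is unique. So the decomposition is the same for all $t\in(0,T)$, and by continuity it is also a product decomposition of $g(0)$.

Let $a_1,\dots,a_m$ be the initial areas of the factors. Each area decreases at the rate $8\pi$, so $a_i\geq8\pi T$. Moreover,
\begin{equation}\label{product}
\frac{\Vol(M,g(0))}{\chi(M)}=\frac{\Vol(\widetilde M,g(0))}{\chi(\widetilde M)}=\frac{a_1\cdots a_m}{2^m}.
\end{equation}
Equality in \eqref{lifespan} thus forces $a_i=8\pi T$ for every $i$. The converse is immediate from \eqref{product}.
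\end{proof}

\section{Applications}

We close with the proofs of the three corollaries.

\begin{proof}[Proof of Corollary \ref{rank}]
The curvature is bounded, since $\Rm\geq0$ and $R+|\nabla f|^2$ is constant. By the strong maximum principle, the universal cover splits as $\widetilde M=N^\rho\times\mathbb{R}^{n-\rho}$, where $N$ is a steady gradient soliton with positive Ricci curvature; see \cite[Lemma 5.1]{DZ}. Theorem \ref{MainTheorem1}, applied to $N$ after scaling, shows that for each $\tilde p\in\widetilde M$ there is $c>0$ such that
\begin{equation}\label{cover}
\Vol\big(B(\tilde p,r)\big)\geq c\,r^{\lceil\rho/2\rceil+n-\rho}\qquad\text{for all large }r.
\end{equation}

The manifold $M$ is noncompact, since it carries the nonconstant convex function $f$. Let $S$ be a soul of $M$. The restriction $f|_S$ is convex, hence constant, so the Ricci tensor of $M$ vanishes on $TS$. The preimage of $S$ in $\widetilde M$ is connected, because $S\subset M$ is a homotopy equivalence. It therefore lies in a single slice $\{y\}\times\mathbb{R}^{n-\rho}$.

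The assertion does not depend on the base point, so we take $p\in S$, with lift $\tilde p$. The preimages of $p$ form a uniformly discrete subset of this slice. Hence there is a constant $c'$ such that, for $r\geq1$, at most $c'r^{n-\rho}$ of them lie in $B(\tilde p,2r)$. By lifting minimal geodesics to $p$, we see that each point of $B(p,r)$ has at most $c'r^{n-\rho}$ preimages in $B(\tilde p,r)$. Thus
\[
\Vol\big(B(\tilde p,r)\big)\leq c'r^{n-\rho}\Vol\big(B(p,r)\big),
\]
and the first assertion follows from \eqref{cover}. The hypothesis of the second assertion then forces $\lceil\rho/2\rceil\leq j$, that is, $\rho\leq2j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{immortal}]
Since $0\leq\Ric\leq g$, Hamilton's distance estimate (\cite[Section 17]{Ha2}; see also \cite[Lemma 8.3]{P}) provides $A=A(n)$ such that
\begin{equation}\label{distortion}
0\leq d_{g(s)}(x,y)-d_{g(t)}(x,y)\leq A(t-s)\qquad\text{for all }x,y\in M\text{ and }0\leq s\leq t.
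\end{equation}
Let $F_i=M\setminus B_{g(0)}(p,i)$, and consider the functions
\[
b^i_t(x)=d_{g(t)}(p,F_i)-d_{g(t)}(x,F_i).
\]
They vanish at $p$, they are $1$-Lipschitz in $x$ with respect to $g(t)$, and they are $A$-Lipschitz in $t$ by \eqref{distortion}. A subsequence therefore converges locally uniformly on $M\times[0,\infty)$ to a function $b_t$ with the same properties. Since $d_{g(t)}(p,F_i)\geq i-At\to\infty$, Hessian comparison shows that $b_t$ is convex with respect to $g(t)$. Finally, $b_0$ is the function \eqref{busemann}. Hence $u_t=\max(b_t,0)$ is a convex exhaustion of speed $A$, and Proposition \ref{growth} gives the result with $c(n)=\gamma_nA^{-m}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ancient}]
If $n$ is even, apply \eqref{lifespan} to the flow on $[t,0)$. If $n=2m+1$ and $t<-1$, the monotonicity of \eqref{functional}, with time measured from $t$, gives
\[
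\Vol\big(M,g(t)\big)\geq2^m(|t|-1)^m\int_ML_m\,dg_{-1}.
\]
At time $-1$ we have $\Rm\geq cg^2$ for some $c>0$. Hence $m!\,L_m\geq c^m\tr(g^{2m})>0$, and the integral on the right is positive.
\end{proof}

\end{document}
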